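# The Grothendieck Conjecture for solvable pro-$p$ Galois groups of higher local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider complete discrete valuation fields of characteristic 0 with imperfect residue field of characteristic $p$, for example higher local fields of dimension at least two. We prove that for $m\ge 3$ every isomorphism between the maximal $m$-step solvable pro-$p$ Galois groups of two such fields is induced by a unique field isomorphism. For $m\le 2$ this statement fails for every such field. No ramification filtration, additional topology, roots of unity or restriction on $p$ is needed. For higher local fields we also determine which open homomorphisms between these groups come from field embeddings.

## 0. Introduction

A finite extension of $\mathbb Q_p$ is not determined by its absolute Galois group [JR]. It is determined by this group together with the ramification filtration [Mo1], and even by the filtered maximal pro-$p$ quotient [Ab2]. Abrashkin [Ab1, Theorem 6] used a higher field-of-norms functor to prove such a local analogue of the Grothendieck Conjecture for $N$-dimensional local fields of mixed characteristic. His theorem assumes that $p\ge3$, that the given isomorphism of absolute Galois groups respects the higher ramification filtration, and that it is continuous for the $P$-topology on abelian quotients of open subgroups. Later work recovers invariants of higher local fields from the group alone [Mu1], or deals with perfect residue fields [Mu2], [MT].

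In this paper we find exactly how many steps of the derived series are needed when $N\ge2$. Let $K^{[m]}$ be the maximal pro-$p$ Galois extension of $K$ of derived length at most $m$, and let $\Gamma_K^{[m]}$ be its Galois group. For $m=\infty$ this is the maximal pro-$p$ extension. Let $K,L$ be complete discrete valuation fields of characteristic 0 with imperfect residue fields of characteristic $p$. We prove that the natural map

$$\{\text{field isomorphisms } K^{[m]}\to L^{[m]} \text{ taking } K \text{ onto } L\}\longrightarrow \operatorname{Isom}(\Gamma_L^{[m]},\Gamma_K^{[m]})$$

is bijective for $3\le m\le\infty$ (Theorem 2). For $m=1,2$ and $K=L$ it is never surjective (Theorem 3). In particular $\operatorname{Out}(\Gamma_K^{[3]})=\operatorname{Aut}(K)$. Abrashkin's theorem for $N\ge2$ follows, with all three assumptions removed. For higher local fields we also show that an open homomorphism between these groups comes from a field embedding if and only if it respects the cyclotomic character (Theorem 4).

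The $m$-step solvable theorems for number fields [ST] and for filtered Galois groups of $p$-adic fields [Hye] recover the $m$-step extension from a quotient of greater length. Here no step is lost.

There are two difficulties. First, Kummer theory and the logarithm give access to addition but not to multiplication. Cup products give relations between wedge products of differentials, but these relations are empty when the differentials form a line. We use a second direction, $d\log\zeta_{p^n}$, which exists modulo roughly $p^n$ in the $n$-th cyclotomic layer. Second, a solvable quotient does not see all cup products in its upper layers. We pass these layers by means of Hodge–Tate periods and a cohomological vanishing statement.

Section 1 fixes notation. Section 2 gives relations between symbols of principal units, using a form of Kurihara's exponential map [Ku]. Section 3 constructs logarithmic derivatives in the cyclotomic tower. In Section 4 we attach to a homomorphism of Galois groups a bounded additive map of fields, and in Section 5 we show that this map is multiplicative. Section 6 treats the last abelian layer. Section 7 recovers the cyclotomic character, starting from Labute's lifting criterion [La]. The main theorems are proved in Section 8.

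The idea of recovering a field from relations in $K_2$ is due to Bogomolov and Tschinkel [BT]. Derivations are used for a related purpose in [OA]. The use of Hodge–Tate theory and of a non-degeneracy condition goes back to Mochizuki [Mo1], [Mo2].

## 1. Preliminaries

### 1.1. Fields and towers

Fix a prime $p$. A *$p$-field* is a complete discrete valuation field of characteristic 0 and residue characteristic $p$. For a $p$-field $K$, let $O_K$ be its valuation ring, $\Gamma_K=\operatorname{Gal}(\bar K/K)$, and $C_K$ the completion of $\bar K$. We normalise the valuation by $v(p)=1$. A *higher local field* of dimension $N$ means a finite extension of $\mathbb Q_p\{\{t_2\}\}\dots\{\{t_N\}\}$. Homomorphisms and cochains on profinite groups are continuous. The notation $F^{[m]}$ is used for any field $F$.

Every embedding $\sigma:K\to L$ of $p$-fields preserves $v$. Indeed, for $a\in O_K$ and $j\ge1$ the element $1+pa^j$ is an $\ell$-th power for all primes $\ell\neq p$. Its image is therefore a unit, which forces $\sigma(a)\in O_L$.

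If $\tilde K/K$ is Galois, an embedding $\sigma:\tilde K\to\bar L$ *induces* $\iota:\Gamma_L\to\operatorname{Gal}(\tilde K/K)$ if $\sigma\circ\iota(h)=h\circ\sigma$ for all $h\in\Gamma_L$. In that case $\sigma(K)\subset L$.

Write the cyclotomic character as $\omega\theta$, where $\omega$ takes values in $\mu_{p-1}$ and $\theta$ in $1+p\mathbb Z_p$. For a $p$-field $M$, let $M_n$ be the fixed field of $\theta \bmod p^n$, and put $M_\infty=\bigcup M_n\subset M^{[1]}$. The inertia subgroup of $\operatorname{Gal}(M_\infty/M)$ is open.

Choose $\varpi$ with $\varpi^{p-1}=-p$, and put $M'=M(\mu_p)=M(\varpi)$. Then $g\varpi=\omega(g)\varpi$ and $M_n'=M(\mu_{p^n})$.

We also fix a $p$-field $M^*$ with algebraically closed residue field such that $M\subset M^*\subset C_M$. To obtain one, adjoin compatible $p$-power roots of lifts of a $p$-basis and take the completed maximal unramified extension.

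### 1.2. Differentials

Put $\Omega_M=\mathbb Q\otimes\varprojlim\Omega_{O_M/\mathbb Z}/p^n$. By Cohen's structure theorem, $M$ is finite over a $p$-field $M^0$ with uniformiser $p$ and the same residue field. The Banach space $\Omega_{M^0}$ has the orthonormal basis $(dt_i)$, where the $t_i$ lift a $p$-basis. The formation of $\Omega$ commutes with finite extensions.

Thus $\Omega_M\ne0$ if and only if the residue field is imperfect. The continuous derivations of $M$ give linear forms which separate the points of $\Omega_{\bar M}=\bar M\otimes_M\Omega_M$. The map $d\log$ is bounded on $M^\times$, so it extends to the $p$-adic completion $\widehat{M^\times}$.

An element $x$ with $dx=0$ is a *constant*. The constants of $M$ form a closed subfield $k$ which is algebraically closed in $M$. The constants of $\bar M$ are the elements algebraic over $k$.

### 1.3. Kummer classes

Let $T$ be $\mathbb Z_p$ with the Galois action given by $\theta$, and put $H^1(M)=H^1(\Gamma_M,T)$. Choose a generator $(\zeta_{p^n})$ of $\mathbb Z_p(1)$. Kummer theory identifies $H^1(M)$ with the $\omega$-eigenspace of $\operatorname{Gal}(M'/M)$ in $\widehat{M'^\times}$. In particular all the maps $H^1(M)\to H^1(\Gamma_M,T/p^j)$ are surjective. The element $\zeta_{p^n}\in H^1(M_n)$ is the class of the cocycle $(\theta-1)/p^n$.

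The surjectivity has the following consequence.

**(1.1)** Let $F/K$ be algebraic with $F\supset K_\infty$. The classes in $H^1(M)$, for the finite subextensions $M$ of $F/K$, restrict to homomorphisms $\Gamma_F\to\mathbb Z_p$ whose common kernel is $\Gamma_{F^{[1]}}$.

Define

$$\varepsilon:O_M\to H^1(M),\quad \varepsilon(a)=\exp(p^4\varpi a),\qquad\qquad \rho:H^1(M)\to\Omega_M,\quad \rho=(p^4\varpi)^{-1}d\log .$$

Both maps are Galois equivariant, and $\rho\varepsilon=d$. The map $\varepsilon$ extends to an injection $M\to H^1(M)_{\mathbb Q}$. Changing $\varpi$ or $(\zeta_{p^n})$ multiplies these maps by elements of $\mathbb Z_p^\times$.

**Lemma 1.1.** *Let $M/K$ be a finite Galois $p$-extension. If $\gamma\in\operatorname{Gal}(M/K)$ acts trivially on the residue field of $M$, then $(\gamma-1)H^1(M)_{\mathbb Q}=\varepsilon((\gamma-1)M)$.*

*Proof.* Extend $\gamma$ to $M'$ by $\gamma\varpi=\varpi$. It has $p$-power order, so $\gamma x/x$ is a principal unit for every $x\in M'^\times$. The principal units are $p$-adically complete. After tensoring with $\mathbb Q$, the logarithm identifies their $\omega$-eigenspace with $\varpi M$. Hence $(\gamma-1)H^1(M)_{\mathbb Q}\subset\varepsilon(M)$. Finally, $\gamma-1$ and $(\gamma-1)^2$ have the same image on any $\mathbb Q$-vector space, because $\gamma$ has finite order. ∎

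The next lemma is part of Hodge–Tate theory for imperfect residue fields [Hy]. We recall the argument.

**Lemma 1.2.** a) *If $w\in C_M$ satisfies $\theta(g)gw=w$ for all $g$ in an open subgroup of $\Gamma_M$, then $w=0$.*

b) *Let $y_1,\dots,y_r$ be cocycles whose classes in $H^1(M)$ are $\mathbb Z_p$-combinations of Kummer classes of elements of $M'^\times$. If $a_i\in M$ and $\sum a_i\rho(y_i)=0$, then there is $z\in C_M$ such that*
$$\theta(g)gz-z=\sum a_iy_i(g)\qquad(g\in\Gamma_M).$$

*Proof.* Part a) is Tate's theorem $H^0(C(1))=0$ [Ta], applied to a finite extension of $M^*$.

For b), restriction to $\Gamma_{M'}$ is injective on $H^1(\Gamma_M,C_M\otimes T)$, so we may assume $M=M'$. Consider Fontaine's square-zero extension $B_{\rm dR}^+/\mathrm{Fil}^2$ of $C_M$ by $C_M(1)$. Since $O_{M^0}$ is formally smooth over $\mathbb Z_p$, the inclusion $M\subset C_M$ lifts to a continuous ring homomorphism $s:M\to B_{\rm dR}^+/\mathrm{Fil}^2$. For $g\in\Gamma_M$, the difference $gs-s$ is a continuous derivation with values in $C_M(1)$.

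Let $\underline x$ be a system of $p$-power roots of $x\in M^\times$, with Kummer cocycle $\kappa_x$. Then $z_x=[\underline x]/s(x)-1\in C_M(1)$ satisfies
$$gz_x-z_x=\kappa_x(g)-\langle gs-s,\,d\log x\rangle .$$
In the linear combination given by the assumed relation, the last terms cancel. ∎

## 2. Symbols of principal units

Fix $n\geq 1$. We write $K_2/p^n$ additively.

**Lemma 2.1** (cf. [Ku]). *For a $p$-field $M$ there is a homomorphism $\Phi:\Omega_{O_M/\mathbb Z}\to K_2(M)/p^n$ which kills exact forms and satisfies $\Phi(a\,db)=\{\exp(p^4ab),b\}$ for $b\neq0$.*

*Proof.* Let $x\ne0$ lie in the maximal ideal. The Artin–Hasse exponential is $e(x)=\prod_{p\nmid i}(1-x^i)^{-\mu(i)/i}$, so the Steinberg relation gives $\{e(x),x\}=0$. Since $\exp(p^2x)=e(x)^{p^2}e(x^p)^{-p}$, we get $\{\exp(p^2x),x\}=0$.

For $a,b\in O_M$ put $\langle a,b\rangle=\{\exp(p^3ab),b\}$, with the value 0 if $b=0$. This is additive in $a$. Taking $x=pab$ gives $\langle a,b\rangle=-\{\exp(p^3ab),pa\}$ for $a\neq 0$, so it is additive in $b$ as well. Also $\langle a,bc\rangle=\langle ab,c\rangle+\langle ac,b\rangle$. Hence $\Phi(a\,db)=p\langle a,b\rangle$ is well defined. Finally,
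$$\Phi(db)=-\{\exp(p^4b),p\}=-\langle b,p\rangle=-p\langle b,1\rangle=0. \qquad\blacksquare$$

**Proposition 2.2.** *The following relations hold in $K_2(M')/p^n$.*

a) *If $a_i,b_i\in O_M$ and $\sum a_i\,db_i$ is exact in $\Omega_{O_M/\mathbb Z}$, then $\sum\{\varepsilon(a_i),\varepsilon(b_i)\}=0$.*

b) *There are $\alpha_n,\beta_n\in O_{(\mathbb Q_p)_n}$ such that, whenever $M=M_n$ and $x\in O_M$,*
$$p^5\{\varepsilon(x),\zeta_{p^n}\}=\{\varepsilon(x\alpha_n),\varepsilon(\beta_n)\}.$$

*Proof.* Apply Lemma 2.1 to $M'$. For a unit $u$ we have $\{\varepsilon(a),u\}=\Phi(\varpi a\,du/u)$. The equation $\varpi^{p-1}=-p$ gives $p\,d\varpi=0$. Differentiating the exponential series modulo $p^n$, we obtain
$$\{\varepsilon(a),\varepsilon(b)\}=\Phi(p^4\varpi^2a\,db).$$
This proves a).

For b), put $\zeta=\zeta_{p^n}$ and
$$\beta_n=\sum_{j\in\mu_{p-1}}\zeta^j,\qquad u=\sum_{j\in\mu_{p-1}}j\zeta^j,\qquad \alpha_n=\frac{p}{\varpi u}.$$
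The sum $\sum_j j\binom jr$ vanishes for $r<p-2$ and is a unit for $r=p-2$. Therefore $v(u)=(p-2)v(\zeta-1)$, and $\alpha_n$ is integral. Both $\alpha_n$ and $\beta_n$ are invariant under $\mu_{p-1}\subset\operatorname{Gal}(\mathbb Q_p(\zeta)/\mathbb Q_p)$. Since $d\beta_n=u\,d\zeta/\zeta$, we have $p\,d\zeta/\zeta=\varpi\alpha_n\,d\beta_n$. Both sides of b) are thus equal to $\Phi(p^4\varpi^2x\alpha_n\,d\beta_n)$. ∎

## 3. Logarithmic derivatives in the cyclotomic tower

Let $N$ be a finite extension of a $p$-field $L$, with $\mu_p\subset N$. Then $N_n=N(\mu_{p^n})$ and $H^1(N_n)=\widehat{N_n^\times}$. Put $C=C_L$.

**Lemma 3.1.** a) *For each continuous derivation $\partial$ of $L$, the sets $\partial\log(N_n^\times)$ are bounded uniformly in $n$.*

b) *For all large $n$ there is a homomorphism $\delta_n:N_n^\times\to p^{-1}O_C/p^{n-2}O_C$ such that $\delta_n(\zeta_{p^n})=1$, $\delta_n(-1)=0$, and*
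$$\delta_n(1-x)=-\frac{x}{1-x}\,\delta_n(x)$$
*whenever $x\ne0$ is integral and $1-x$ is a unit.*

It is essential that the bound $p^{-1}$ in b) does not depend on $N$.

*Proof.* a) Write $N=N^0(t)$ with $t$ integral, and let $f$ be the minimal polynomial of $t$. The valuation ring of $N^0(\mu_{p^n})$ is $O_{N^0}[\zeta_{p^n}]$, and the minimal polynomial of $t$ over this field divides $f$. Hence $f'(t)O_{N_n}\subset O_N[\zeta_{p^n}]$. Since $\partial\zeta_{p^n}=0$, the sets $\partial(O_{N_n})$ are uniformly bounded. The claim follows because $N_n^\times$ is generated by elements $x$ with $0\le v(x)\le1$.

b) Let $k\subset N^*$ be the fraction field of the Witt ring of the residue field. Put $F=N^*(\mu_{p^n})$ and choose a uniformiser $\pi$ of $F$. The module $\Omega_{O_F/O_k}$ is generated by $d\pi$. Its annihilator is the different of $F/k$, which has valuation at least $n-1$. Thus $d/d\pi$ is a derivation $O_F\to O_F/p^{n-1}$.

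Let $u\in O_F$ lift $d\zeta_{p^n}/d\pi$. The quotient of $\Omega_{O_F/O_k}$ by $d\zeta_{p^n}$ is $\Omega_{O_F/O_{k(\mu_{p^n})}}$. By Tate [Ta, §3.2], the valuation of the different of $F/k(\mu_{p^n})$ tends to 0. Therefore $v(u)\to0$, and $v(u\pi)\le1$ for large $n$. For a unit $x_0$ put
$$\delta_n(\pi^jx_0)=\frac{\zeta_{p^n}}{u}\Big(\frac j\pi+\frac1{x_0}\frac{dx_0}{d\pi}\Big).$$
For non-zero integral $x$ we have $x\delta_n(x)=\zeta_{p^n}u^{-1}dx/d\pi$, and all the assertions follow. ∎

Fix a non-principal ultrafilter on $\mathbb N$. Let $\mathcal C$ be the ring of bounded sequences in $C$, modulo those tending to 0 along the ultrafilter. This is a valued field containing $C$.

Let $W$ be the product of copies of $\mathcal C$, one for each continuous derivation $\partial$ of $L$ and one more, called the *last coordinate*. Let $\mathbf e\in W$ have last coordinate 1 and all other coordinates 0. By Lemma 3.1 there is a homomorphism
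$$\Lambda:\prod_n\widehat{N_n^\times}\to W,\qquad (y_n)\mapsto\big((\partial\log y_n)_\partial,\ \delta_n(y_n)\big).$$
It sends $(\zeta_{p^n})$ to $\mathbf e$, and the last coordinates of its values have valuation at least $-1$.

**Proposition 3.2.** *Let $x_1,\dots,x_r,y_1,\dots,y_r\in\prod_n\widehat{N_n^\times}$ satisfy $\sum_i\{x_{i,n},y_{i,n}\}=0$ in $K_2(N_n)/p^n$ for all $n$. Then $\sum_i\Lambda x_i\wedge\Lambda y_i=0$ in $\bigwedge^2_{\mathcal C}W$.*

*Proof.* It is enough to check each $2\times2$ minor. Let $f,g$ be two of the maps $\partial\log$, $\delta_n$. They are bounded uniformly in $n$, kill $-1$, and satisfy the identity in Lemma 3.1 b).

It follows that $f(x)g(y)-g(x)f(y)$ vanishes modulo $p^{n-c}$ when $x+y=1$, with $c$ independent of $n$. Indeed, exchanging $x$ and $y$, or replacing $x$ by $1/x$, reduces this to the case where $x$ is integral and $y$ is a unit. After enlarging $c$, this expression therefore defines a homomorphism $K_2(N_n)/p^n\to C/p^{n-c}O_C$. Now let $n\to\infty$. ∎

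## 4. A bounded map attached to a homomorphism

### 4.1. The setting

Let $K,L$ be $p$-fields, and let $E/K$ be a Galois pro-$p$ extension containing $K_\infty$. Put
$$P=E^{[1]},\qquad\tilde K=E^{[2]},\qquad G=\operatorname{Gal}(\tilde K/K),\qquad G_M=\operatorname{Gal}(\tilde K/M).$$
The main example is $E=K^{[m-2]}$ with $3\le m\le\infty$. Then $G=\Gamma_K^{[m]}$.

Let $\iota:\Gamma_L\to G$ be a homomorphism with $\theta\circ\iota=\theta$. If $M\subset P$ is finite over $K$, then by (1.1) all cocycles $\Gamma_M\to T$ factor through $G_M$. So we have a map $\iota^*:H^1(M)\to H^1(N)$ whenever $N/L$ is finite and $\iota(\Gamma_N)\subset G_M$. The cocycle formula in 1.3 shows that $\iota^*\zeta_{p^n}=\zeta_{p^n}$. Define
$$D=\rho\circ\iota^*\circ\varepsilon:\ O_P\longrightarrow\Omega_{\bar L}.$$
This map is additive and satisfies $D\circ\iota(h)=h\circ D$. We call $\iota$ *non-degenerate* if $D(O_E)\ne0$.

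If $\iota$ is induced by an embedding $\sigma$, then $\iota^*\varepsilon=c\,\varepsilon\sigma$ and $D=c\,d\circ\sigma$ for some $c\in\mathbb Z_p^\times$.

**Lemma 4.1.** *Let $K_n\subset J\subset M$ be finite extensions of $K$, with $J\subset E$ and $M\subset P$. Suppose $\iota(\Gamma_N)\subset G_M$ and $\mu_{p^n}\subset N$. If $x_i\in H^1(J)$ and $y_i\in H^1(M)$ satisfy $\sum\{x_i,y_i\}=0$ in $K_2(M')/p^n$, then $\sum\{\iota^*x_i,\iota^*y_i\}=0$ in $K_2(N)/p^n$.*

*Proof.* Modulo $p^n$, the $x_i$ and $y_i$ are characters of $\Gamma_M$. Since $[M':M]$ is prime to $p$, we have $\sum x_i\cup y_i=0$. Hence there is $u:\Gamma_M\to\mathbb Z/p^n$ with
$$u(gh)=u(g)+u(h)+\sum x_i(g)y_i(h).$$
The $x_i$ vanish on $\Gamma_P$, so $u$ restricts to a character of $\Gamma_P$ and vanishes on $\Gamma_{\tilde K}$. Thus $u$ factors through $G_M$.

Pulling back by $\iota$ gives $\sum\iota^*x_i\cup\iota^*y_i=0$. We conclude by the Merkurjev–Suslin isomorphism $K_2(N)/p^n\simeq H^2(\Gamma_N,\mu_{p^n}^{\otimes2})$ [MS]. ∎

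### 4.2. An algebraic lemma

**Lemma 4.2.** *Let $R_0\subset R$ be commutative rings and let $W$ be a vector space over a field $\mathcal C$ of characteristic 0. Let $\mathbf D:R\to W$ be additive. Suppose that $\mathbf D(R_0)$ spans a space of dimension at least two, and that*
$$\mathbf Da\wedge\mathbf D(by)+\mathbf Db\wedge\mathbf D(ay)=\mathbf D(ab)\wedge\mathbf Dy\qquad(a,b\in R_0,\ y\in R).\tag{4.1}$$
*Then there is an additive map $\tau:R\to\mathcal C$ with $\tau(1)=1$ such that, for $a\in R_0$ and $y\in R$,*
$$\mathbf D(ay)=\tau(a)\mathbf Dy+\tau(y)\mathbf Da,\qquad\tau(ay)=\tau(a)\tau(y).$$

*Proof.* Let $a\in R_0$ with $\mathbf Da\ne0$. Taking $a=b=y$ in (4.1) gives $\mathbf D(a^2)=2s(a)\mathbf Da$ for a scalar $s(a)$. Taking $a=b$ then gives
$$\mathbf D(ay)=s(a)\mathbf Dy+t(a,y)\mathbf Da,$$
where the scalar $t(a,y)$ is additive in $y$.

Suppose that $\mathbf Da$ and $\mathbf Db$ are independent. Comparing the two formulas for $\mathbf D(ab)$ gives $t(a,b)=s(b)$. Substitution in (4.1) gives $t(a,y)=t(b,y)$. Any two non-zero vectors of $\mathbf D(R_0)$ are independent, or are both independent of a third. So $\tau(y)=t(a,y)$ does not depend on $a$, and $s(a)=\tau(a)$. This proves the first identity when $\mathbf Da\ne0$. It follows for all $a$ by additivity.

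Expanding $\mathbf D(aby)$ in two ways, we find
$$(\tau(by)-\tau(b)\tau(y))\,\mathbf Da=(\tau(ay)-\tau(a)\tau(y))\,\mathbf Db .$$
Choosing $b$ with $\mathbf Db\notin\mathcal C\,\mathbf Da$ proves the second identity. Since $\mathbf D\neq0$, we have $\tau\ne0$, and so $\tau(1)=1$. ∎

### 4.3. Construction of the map

**Proposition 4.3.** *Suppose that $\iota$ is non-degenerate. There is a unique additive map $\tau:O_P\to\bar L$ such that*
$$D(ay)=\tau(a)Dy+\tau(y)Da\qquad(a\in O_E,\ y\in O_P).\tag{4.2}$$
*It has the following properties.*

a) *$\tau(1)=1$, $\tau(ay)=\tau(a)\tau(y)$ for $a\in O_E$, and $\tau\circ\iota(h)=h\circ\tau$.*

b) *$\tau(O_P)$ is bounded.*

c) *If $dy=\sum y_i\,da_i$ in $\Omega_{O_P/\mathbb Z}$, with $a_i\in O_E$ and $y,y_i\in O_P$, then $Dy=\sum\tau(y_i)Da_i$.*

*Proof.* Write $D_\partial=\langle\partial,D\rangle$. Fix $x\in O_E$ and $\partial$ with $D_\partial x\ne0$. Identity (4.2) forces
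$$\tau(x)=\frac{D_\partial(x^2)}{2D_\partial x},\qquad\tau(y)=\frac{D_\partial(xy)-\tau(x)D_\partial y}{D_\partial x}.\tag{4.3}$$
This proves uniqueness.

**4.3.1. Existence and a).** Take finite extensions $J\subset M$ of $K$ with $x\in J\subset E$ and $M\subset P$. Take a finite $N\supset L(\mu_p)$ with $\iota(\Gamma_N)\subset G_M$. Then $\iota(\Gamma_{N_n})\subset G_{M_n}$ for all $n$. Put
$$R_0=\prod_nO_{J_n},\qquad R=\prod_nO_{M_n},\qquad \mathbf Dy=(p^4\varpi)^{-1}\Lambda\big((\iota^*\varepsilon(y_n))_n\big).$$
For $y\in O_M\subset R$, the $\partial$-coordinate of $\mathbf Dy$ is $D_\partial y$.

Propositions 2.2 and 3.2, together with Lemma 4.1, give two facts. First, for $a_i\in R_0$ and $y_i\in R$,
$$\sum\mathbf Da_i\wedge\mathbf Dy_i=0\quad\text{if all the forms }\sum_i a_{i,n}\,dy_{i,n}\text{ are exact}.\tag{4.4}$$
Second, with $\alpha=(\alpha_n)$ and $\beta=(\beta_n)$ in $R_0$,
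$$p\varpi^{-1}\,\mathbf Dx\wedge\mathbf e=\mathbf D(x\alpha)\wedge\mathbf D\beta.\tag{4.5}$$

The identity $a\,d(by)+b\,d(ay)-ab\,dy=d(aby)$ and (4.4) imply (4.1). The left side of (4.5) is non-zero, so $\mathbf D(R_0)$ spans a space of dimension at least two. Lemma 4.2 now gives $\tau:R\to\mathcal C$.

On $O_M$ this map is given by (4.3). It therefore takes values in $\bar L$ and does not depend on $J,M,N$. This proves (4.2) and a), the equivariance being a consequence of uniqueness.

**4.3.2. Boundedness.** Fix $J=K(x)$ and let $M$ and $N$ vary. On $R_0$, the $\partial$-coordinate of $\mathbf D$ can be computed in the cyclotomic tower of one fixed finite extension of $L$. By Lemma 3.1 a), it is bounded independently of $M$ and $N$. Formula (4.3), read in this coordinate, shows that the same holds for $\tau(R_0)$.

Take the minor of (4.5) formed by the $\partial$-coordinate and the last coordinate. Its left side is $p\varpi^{-1}D_\partial x$. Hence, for $a=x\alpha$ or $a=\beta$, the last coordinate of $\mathbf Da$ has valuation at most a constant independent of $M$ and $N$.

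On the other hand, the last coordinate of every value of $\mathbf D$ has valuation at least $-6$. The last coordinate of the identity
$$\tau(y)\mathbf Da=\mathbf D(ay)-\tau(a)\mathbf Dy$$
now bounds $\tau(y)$, uniformly for $y\in O_M$ and independently of $M$.

**4.3.3. Property c).** Enlarge $J$ and $M$ so that $a_i\in J$ and the given relation holds in $\Omega_{O_M/\mathbb Z}$. For $a\in R_0$, the form $a\,dy+\sum a_i\,d(ay_i)$ is exact. By (4.4),
$$\mathbf Da\wedge\Big(\mathbf Dy-\sum\tau(y_i)\mathbf Da_i\Big)+\tau(a)\sum\mathbf Da_i\wedge\mathbf Dy_i=0.$$
Since $\mathbf D1=0$, taking $a=1$ shows that the last sum is zero. The vector in parentheses is then parallel to every $\mathbf Da$, so it vanishes. ∎

## 5. Multiplicativity

By Proposition 4.3 b), $\tau$ extends to a continuous $\mathbb Q_p$-linear equivariant map $\hat P\to C_L$, where $\hat P$ is the completion of $P$.

**Proposition 5.1.** *The map $\tau$ is multiplicative. Hence it restricts to an equivariant field embedding $P\to\bar L$.*

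*Proof.* Consider
$$Z=\{z\in\hat P:\ \tau(zx)=\tau(z)\tau(x)\text{ for all }x\in\hat P\}.$$
This is a closed subfield of $\hat P$ containing $E$.

Let $J\subset E$ be finite over $K$, and let $a_i,y_i,z$ be as in Lemma 1.2 b) for the field $J$. The cocycles $y_i$ vanish on $\Gamma_P$, so $z\in\hat P$ by the Ax–Sen–Tate theorem [Ax].

We claim that $z\in Z$. Let $x\in P$, and suppose that $g=\iota(h)$ fixes $J(x)$. Since $\tau(a_ix)=\tau(a_i)\tau(x)$, we have
$$\theta(h)h\,\tau(zx)-\tau(zx)=\tau(x)\sum y_i(g)\tau(a_i).$$
Subtract $\tau(x)$ times the same equation for $x=1$. We find that $w=\tau(zx)-\tau(z)\tau(x)$ satisfies $\theta(h)hw=w$. This holds for all $h$ in an open subgroup, so $w=0$ by Lemma 1.2 a). The claim follows by continuity.

Now let $g\in\Gamma_E$ fix $Z$ pointwise. By the claim, $\sum a_iy_i(g)=0$ for every relation $\sum a_i\rho(y_i)=0$ as above. The relation $d(b^2)=2b\,db$, for $b\in O_J$, gives
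$$\varepsilon(b^2)(g)=2b\,\varepsilon(b)(g).$$
Both cocycle values lie in $\mathbb Z_p$, so $\varepsilon(b)(g)=0$ for $b\notin\mathbb Q_p$. Taking $J\ne\mathbb Q_p$ and using additivity, we get this for all $b\in O_J$.

Let $y$ be the $\omega$-component of the Kummer class of an element of $J'^\times$. Then $\rho(y)$ is a finite sum $\sum a_i\,db_i$ with $a_i\in J$ and $b_i\in O_J$, so $y(g)=0$. Such classes are $p$-adically dense in $H^1(J)$. By (1.1), $g\in\Gamma_P$.

Finally, $C_K$ is the completed algebraic closure of the complete field $Z$. By [Ax], $Z$ is therefore the fixed field of its pointwise stabiliser in $\Gamma_K$ (cf. [IZ]). This stabiliser is $\Gamma_P$, so $Z=\hat P$. ∎

## 6. The last abelian layer

### 6.1. The structure of the last layer

Keep the notation of 4.1. Put $X=\operatorname{Gal}(\tilde K/P)$ and $Q=\operatorname{Gal}(P/K)$. We write the $Q$-module $X$ additively.

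**Lemma 6.1.** *If $B\subset\operatorname{Gal}(P/K_\infty)$ is a topologically finitely generated closed subgroup, then $H^2(\Gamma_{P^B},\mathbb Q_p/\mathbb Z_p)=0$.*

*Proof.* Put $F=P^B(\mu_p)$. We show that $\Omega_{O_{\bar K}/O_F}=0$. This implies that the completion of $F$ is perfectoid [GR, Proposition 6.6.6]. By tilting [Sch, Theorem 3.7], $\Gamma_F$ is then the absolute Galois group of a field of characteristic $p$. So it has $p$-cohomological dimension at most 1, and the lemma follows.

The module $V=\Omega_{O_{\bar K}/\bar{\mathbb Z}_p}$ is $p$-divisible, and it is torsion-free by [GR, Theorem 6.5.20]. Thus it is a $\bar K$-vector space, spanned by the $db$ with $b\in O_K$ transcendental over $\mathbb Q_p$. The module $\Omega_{\bar{\mathbb Z}_p/\mathbb Z_p}$ is generated by the $d\zeta_{p^n}$ [Fo]. Hence $\Omega_{O_{\bar K}/O_F}=V/V_F$, where $V_F$ is the $O_{\bar K}$-span of $dO_F$.

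Fix such an element $b$. The map $a\mapsto\varepsilon(a)|_B$ is $\mathbb Z_p$-linear from $O_K$ to $\operatorname{Hom}(B,\mathbb Z_p)$, which has finite rank. So it kills $q(b)$ for some non-constant polynomial $q$ over $\mathbb Z_p$.

The unit $y=\exp(p^4\varpi q(b))$ is then a $p^j$-th power in $F$ for every $j$, so $dy/y\in p^jV_F$. Also $dy/y\equiv p^4\varpi q'(b)\,db \pmod{p^jV_F}$. Since $q'(b)\ne0$, we get $\bar K\,db\subset V_F$. Therefore $V_F=V$. ∎

**Lemma 6.2.** a) *If $g\in\operatorname{Gal}(P/K_\infty)$ has infinite order, then $g-1$ is injective on $X$.*

b) *If $g_1,g_2\in\operatorname{Gal}(P/K_\infty)$ generate a group isomorphic to $\mathbb Z_p^2$, then $g_2-1$ is injective on $X/(g_1-1)X$.*

*Proof.* For a field $F$ write $\mathcal H(F)=H^1(\Gamma_F,\mathbb Q_p/\mathbb Z_p)$. The Pontryagin dual of $X$ is $\mathcal H(P)$.

The Hochschild–Serre sequence for the $\mathbb Z_p$-extension $P/P^g$ embeds $\mathcal H(P)/(g-1)\mathcal H(P)$ into $H^2(\Gamma_{P^g},\mathbb Q_p/\mathbb Z_p)$. This group is zero by Lemma 6.1, which proves a). The same sequence shows that $\mathcal H(P^g)\to\mathcal H(P)^g$ is surjective.

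For b), apply the argument to $P^{g_1}/P^{\langle g_1,g_2\rangle}$. It shows that $g_2-1$ is surjective on $\mathcal H(P^{g_1})$. Hence it is surjective on $\mathcal H(P)^{g_1}$, which is the dual of $X/(g_1-1)X$. ∎

### 6.2. Open homomorphisms

**Theorem 1.** *Let $K,L$ be $p$-fields and let $3\le m\le\infty$. Let $\iota:\Gamma_L\to\Gamma_K^{[m]}$ be a homomorphism with open image which satisfies $\theta\circ\iota=\theta$ and is non-degenerate. Then $\iota$ is induced by a unique embedding $K^{[m]}\to\bar L$. The image of this embedding lies in $L^{[m]}$.*

*Proof.* Take $E=K^{[m-2]}$. The last assertion holds because $\iota$ factors through $\Gamma_L^{[m]}$. Any embedding which induces $\iota$ satisfies (4.2), so it agrees with $\tau$ on $P$. If $m=\infty$, then $P=\tilde K$ and Proposition 5.1 finishes the proof. Assume from now on that $m<\infty$.

Extend $\tau|_P$ to an embedding $\sigma:\bar K\to\bar L$, and let $\iota_0:\Gamma_L\to G$ be the homomorphism which it induces. Then $\iota(h)=f(h)\iota_0(h)$ for a cocycle $f:\Gamma_L\to X$. We shall prove that $f$ is a coboundary. Choose $\varpi$ and $(\zeta_{p^n})$ in $\bar L$ to be the images under $\sigma$ of those in $\bar K$. Then $\iota_0^*\varepsilon=\varepsilon\sigma$.

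**6.2.1. We have $D=d\circ\sigma$ on $O_P$.** For finite $J\subset E$, the cocycles in $H^1(J)$ factor through $\operatorname{Gal}(P/J)$, where $\iota$ and $\iota_0$ agree. This proves the equality on $O_E$.

For $y\in O_P$, differentiating its minimal polynomial over $E$ gives a relation $d(p^jy)=\sum y_i\,da_i$ with $a_i\in O_E$. Proposition 4.3 c) gives $Dy=d\sigma(y)$.

**6.2.2. Choice of an element of $\Gamma_L$.** By non-degeneracy, $\sigma(x)$ is non-constant for some $x\in O_K$. Let $\breve L$ be the completed maximal unramified extension of $L$, let $k$ be its field of constants, and put $S=\ker(\Gamma_{\breve L}\to\Gamma_k)$.

The class $\varepsilon(\sigma x)$ does not vanish on $S$. Otherwise it would be inflated from $H^1(k)$, which is killed by $\rho$, whereas $d\sigma(x)\ne0$ in $\Omega_{\breve L}$.

Choose $h\in S$ with $\varepsilon(\sigma x)(h)\neq0$, and let $g\in Q$ be the image of $\iota(h)$. Then $h$ lies in the inertia group and fixes all constants. Consequently $g$ fixes $K_\infty$ and acts trivially on the residue field of $P$. It has infinite order because $\varepsilon(x)(g)\ne0$.

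**6.2.3. The cocycle $f$ vanishes on $H=\ker(\Gamma_L\to Q)$.** Let $M\subset P$ be finite and Galois over $K$, and put $N=L\sigma(M)$. The map
$$\phi=\iota^*-\iota_0^*:H^1(M)_{\mathbb Q}\to H^1(N)_{\mathbb Q}$$
satisfies $\phi g=h\phi$.

Let $y\in H^1(M)$. By Lemma 1.1 and 6.2.1 we have $\rho\phi((g-1)y)=0$. Lemma 1.1 also gives
$$\phi((g-1)y)=(h-1)\phi(y)=\varepsilon(b)\quad\text{with } b\in(h-1)N.$$
So $b$ is a constant, and $hb=b$. Since $(h-1)N\cap N^h=0$, we obtain $\phi((g-1)y)=0$.

The restriction of $\phi(y)$ to $H$ is the homomorphism $y\circ f$. Thus $(g-1)y$ vanishes on $f(H)$ for all $M$ and $y$. By (1.1), $g$ fixes $f(H)$ pointwise. By Lemma 6.2 a), $f(H)=0$.

**6.2.4. The cocycle $f$ is a coboundary.** By 6.2.3, $f$ is a cocycle on the image $Q_0$ of $\Gamma_L$ in $Q$, which is an open subgroup.

The abelian pro-$p$ group $A=\operatorname{Gal}(P/E)$ is torsion-free by (1.1). It is not procyclic, since otherwise $\Gamma_K^{[\infty]}$ would be solvable. This is impossible: the image of $\Gamma_K$ in $\Gamma_{\mathbb Q_p}^{[\infty]}$ contains an open subgroup of the inertia group, which is a free pro-$p$ group of infinite rank. Hence $A_0=A\cap Q_0$ contains elements $g_1,g_2$ generating $\mathbb Z_p^2$.

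We have $(g_2-1)f(g_1)=(g_1-1)f(g_2)$, so $f(g_1)\in(g_1-1)X$ by Lemma 6.2 b). After subtracting a coboundary we may assume $f(g_1)=0$.

For $a\in A_0$ we then have $(g_1-1)f(a)=0$, so $f(a)=0$ by Lemma 6.2 a). Since $A_0$ is normal in $Q_0$, all values of $f$ lie in $X^{A_0}=0$.

Thus $\iota$ is conjugate to $\iota_0$ by an element of $X$, and so it is induced by an embedding. Two such embeddings agree on $P$. They therefore differ by an element of $X$ fixed by $Q_0$, and this element is zero. ∎

## 7. The cyclotomic character

### 7.1. Criteria for non-degeneracy

**Lemma 7.1.** *In the setting of 4.1, $\iota$ is non-degenerate in each of the following cases.*

a) *The residue field of $L$ is imperfect, and $\iota^*:H^1(K_n)\to H^1(L_n)$ is surjective for all $n$.*

b) *The image of $\iota$ is open, $K$ has infinite degree over $\mathbb Q_p$, and $L$ is a higher local field.*

*Proof.* For large $n$, the groups $\operatorname{Gal}(L_n/L_{n-1})$ and $\operatorname{Gal}(K_n/K_{n-1})$ have order $p$ and act trivially on the residue fields. Let $h\in\Gamma_{L_{n-1}}$ generate the first group. Then $g=\iota(h)$ generates the second. By Lemma 1.1 there is a $\mathbb Q_p$-linear map
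$$\phi:(g-1)K_n\to(h-1)L_n\qquad\text{with}\qquad\iota^*\varepsilon=\varepsilon\phi .$$
On its domain $D=d\circ\phi$, so it suffices to find a non-constant value of $\phi$.

In case a), $\phi$ is surjective. Its target is a non-zero $L$-vector space, so it contains a non-constant element.

In case b), $\iota^*$ has torsion kernel, so $\phi$ is injective. Its source has infinite dimension over $\mathbb Q_p$. The constants of $\mathbb Q_p\{\{t_2\}\}\dots\{\{t_N\}\}$ are $\mathbb Q_p$, so the constants of $L_n$ have finite degree over $\mathbb Q_p$. ∎

### 7.2. A non-zero cup product

**Lemma 7.2.** *Let $N^-\subset N\subset N^+$ be $p$-fields with imperfect residue fields and $[N^+:N]=p$. Suppose that $N^+/N^-$ is cyclic of degree $p^2$ and that its Galois group acts trivially on the residue field. Let $\xi\in H^1(\Gamma_N,\mathbb Z/p)$ define $N^+/N$. Then $\xi\cup\xi'\ne0$ for some $\xi'\in H^1(\Gamma_N,\mathbb Z/p)$.*

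*Proof.* Write $v(N^\times)=e^{-1}\mathbb Z$, and let $\gamma$ generate $\operatorname{Gal}(N^+/N^-)$. On $N^+$, the operator $\gamma-1$ raises valuations by at least $1/(pe)$. Since $\gamma^p-1\equiv(\gamma-1)^p$ modulo $p(\gamma-1)$, the operator $\gamma^p-1$ raises them by at least
$$t=\min\big(2/(pe),\ 1/(p-1)\big).$$
Note that $pt>1/e$.

The same estimate holds on $F=N^+(\varpi)$, because the projectors onto the subspaces $\varpi^iN^+$ do not decrease valuations. The trace of $F/N'$ is congruent to $(\gamma^p-1)^{p-1}$ modulo $p$, so it raises valuations by at least $(p-1)t$.

Suppose that $1+b\in N'$ is a norm from $F$, with $0<v(b)\le1/e$. Then it is the norm of a principal unit $1+z$. Expanding the norm gives
$$b=\operatorname{Nm}(z)+r,\qquad v(r)\ge v(z)+(p-1)t,$$
since $r$ is a sum of traces of monomials in the conjugates of $z$. As $v(b)<pt$, we must have $v(z)<t$. Hence $b$ is $z^p$ times a principal unit.

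Assume now that all the cup products $\xi\cup\xi'$ vanish. Then every principal unit in the $\omega$-eigenspace of $N'^\times$ is a norm from $F$. Choose $b_0\in\varpi N$ with $0<v(b_0)\le1/e$. For $a\in O_N^\times$, the $\omega$-component of $1+ab_0$ is $1+b$, where $b/(ab_0)$ is a principal unit. So each $ab_0$ is a $p$-th power in $F$ up to a principal unit.

In particular $v(b_0)/p\in v(F^\times)$. This number is not in $v(N'^\times)$, because $[N':N]<p$. Thus $F$ and $N'$ have the same residue field, which is separable over that of $N$. But every residue class of $N$ is a $p$-th power in the residue field of $F$. This contradicts imperfectness. ∎

### 7.3. Invariance of the character

**Proposition 7.3.** *Let $K,L$ be $p$-fields with imperfect residue fields and let $3\le m\le\infty$. Every isomorphism $\iota:\Gamma_L^{[m]}\to\Gamma_K^{[m]}$ satisfies $\theta\circ\iota=\theta$.*

*Proof.* Put $\psi=\theta\circ\iota$ and $\eta=\psi/\theta$.

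**7.3.1. The image of inertia under $\eta$ is finite.** Otherwise it contains $1+p^{j-1}\mathbb Z_p$ for some $j\ge3$. The fixed fields of $\eta$ modulo $p^{j-1}$, $p^j$ and $p^{j+1}$ are then fields $N^-\subset N\subset N^+$ as in Lemma 7.2. On $\Gamma_N$ we have $\eta\equiv1+p^j\xi \pmod{p^{j+1}}$.

Cocycles of $\Gamma_N$ with values in $\mathbb Z/p^i(\psi)$ factor through $\operatorname{Gal}(L^{[2]}/N)$. Transporting the surjectivity in 1.3 by $\iota$, we see that such cocycles lift from level $p^j$ to level $p^{j+1}$.

Given $\xi'\in H^1(\Gamma_N,\mathbb Z/p)$, lift it to a $\theta$-cocycle $c$ modulo $p^{j+1}$. Modulo $p^j$ this is also a $\psi$-cocycle. Lift it as such to $c+p^ju$. Subtracting the two cocycle identities gives
$$u(gh)-u(g)-u(h)=\xi(g)\xi'(h)\quad\text{in }\mathbb Z/p.$$
So $\xi\cup\xi'=0$ for all $\xi'$, contrary to Lemma 7.2.

**7.3.2. The character $\eta$ is trivial.** Apply 7.3.1 to both $\iota$ and $\iota^{-1}$. The fixed fields of $\ker\eta$ and of $\iota(\ker\eta)$ are discretely valued, with imperfect residue fields. Let $\mathcal L$ and $\mathcal K$ be their completions.

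Completion does not change their absolute Galois groups. So $\iota$ gives a homomorphism as in 4.1 for the fields $\mathcal K$, $\mathcal L$ and $E=\mathcal KK^{[m-2]}$. It is non-degenerate by Lemma 7.1 a). Proposition 4.3 gives a $\mathbb Q_p$-linear embedding $\tau:E\to\bar{\mathcal L}$.

This embedding is characterised by (4.2) and does not depend on the choices in 1.3. For every $h\in\Gamma_L$, the pair $(\iota(h),h)$ is an automorphism of the data which define it. Hence $\tau\circ\iota(h)=h\circ\tau$. Restricting to $(\mathbb Q_p)_\infty\subset E$ gives $\theta(\iota(h))=\theta(h)$. ∎

## 8. The Grothendieck Conjecture for solvable quotients

### 8.1. Isomorphisms

**Theorem 2.** *Let $p$ be any prime, let $K,L$ be $p$-fields with imperfect residue fields, and let $3\le m\le\infty$. Every isomorphism of profinite groups $\iota:\Gamma_L^{[m]}\to\Gamma_K^{[m]}$ is induced by a unique field isomorphism $K^{[m]}\to L^{[m]}$. This isomorphism takes $K$ onto $L$.*

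*Proof.* By Proposition 7.3 and Lemma 7.1 a), Theorem 1 applies to $\iota$ and to $\iota^{-1}$. It gives unique embeddings $K^{[m]}\to L^{[m]}$ and $L^{[m]}\to K^{[m]}$ which induce them. Both composites induce the identity of the Galois group. By the uniqueness in Theorem 1, both composites are the identity. ∎

**Corollary 8.1.** *For such $K$ and $L$, every isomorphism $\iota:\Gamma_L\to\Gamma_K$ is induced by a unique isomorphism $\bar K\to\bar L$.*

*Proof.* Let $M/K$ and $N/L$ be finite Galois extensions which correspond under $\iota$. Theorem 2 gives $\sigma_M:M^{[\infty]}\to N^{[\infty]}$. By uniqueness, $\sigma_M$ is equivariant for all of $\Gamma_L$, and the maps $\sigma_M$ are compatible as $M$ grows. ∎

This contains [Ab1, Theorem 6] for $N\ge2$.

### 8.2. Two steps do not suffice

The automorphism used below for $m=2$ is a generalised inner automorphism of a metabelian group, cf. [En].

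**Theorem 3.** *For every $p$-field $K$ and for $m=1,2$, the group $\Gamma_K^{[m]}$ has an automorphism which is not induced by a field automorphism of $K^{[m]}$.*

*Proof.* For $m=1$ take inversion, which does not preserve $\theta$.

Let $G=\Gamma_K^{[2]}$ and $X=[G,G]$. Choose $\gamma\in G$ and $n$ such that $\gamma$ acts non-trivially on $K_n$. The map $c(g)=\gamma g\gamma^{-1}g^{-1}$ is a cocycle with values in the abelian group $X$. Hence $\alpha(g)=c(g)^{-1}g$ is an endomorphism of $G$. It is the identity on $G/X$, and it acts on $X$ by the unit $2-\gamma$ of $\mathbb Z_p[[G/X]]$. So $\alpha$ is an automorphism.

For a cocycle $y$ in $H^1(K_n)$ we have $y(\alpha(g))=2y(g)-y(\gamma g\gamma^{-1})$. Consequently
$$\alpha^*\varepsilon(a)=\varepsilon\big(2a-\theta(\gamma)\gamma^{-1}a\big)\qquad(a\in O_{K_n}).$$
If $\alpha$ were induced by $\sigma$, then $2-\theta(\gamma)\gamma^{-1}$ would be a scalar multiple of $\sigma$ on $K_n$. This contradicts the linear independence of distinct field embeddings. ∎

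*Remark.* Theorem 3 shows that the bound $m\ge3$ in Theorem 2 is optimal. It leaves open whether the abstract group $\Gamma_K^{[2]}$ determines the isomorphism class of $K$.

*Remark.* Imperfectness cannot be dropped from Theorem 2. For odd $p$, the group $\Gamma_{\mathbb Q_p}^{[\infty]}$ is free pro-$p$ of rank 2. So for every $m$ the group $\Gamma_{\mathbb Q_p}^{[m]}$ has automorphisms which do not preserve $\theta$.

### 8.3. Open homomorphisms for higher local fields

**Theorem 4.** *Let $K,L$ be higher local fields of mixed characteristic $(0,p)$, with $K$ of dimension at least two, and let $3\le m\le\infty$. A homomorphism $\iota:\Gamma_L^{[m]}\to\Gamma_K^{[m]}$ with open image is induced by a field embedding $K^{[m]}\to L^{[m]}$ if and only if $\theta\circ\iota=\theta$. The embedding is then unique.*

*Proof.* The condition is necessary because embeddings of $p$-fields are $\mathbb Q_p$-linear. If it holds, then $\iota$ is non-degenerate by Lemma 7.1 b), and Theorem 1 applies. ∎

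*Remark.* The condition on $\theta$ is not automatic for open homomorphisms. If $L$ has dimension at least three, the maximal pro-$p$ Galois group of its first residue field is free of rank $2^{\aleph_0}$. It therefore maps onto $\Gamma_K^{[m]}$. The resulting surjection $\Gamma_L^{[m]}\to\Gamma_K^{[m]}$ kills inertia, so it does not respect $\theta$.
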